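\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\def\IZ{\mathbb Z}
\def\IQ{\mathbb Q}
\def\IC{\mathbb C}
\def\IF{\mathbb F}
\def\IT{\mathbb T}
\def\Sc{\mathcal S}
\def\Oc{\mathcal O}
\def\Dc{\mathcal D}
\def\Tc{\mathcal T}
\def\Uc{\mathcal U}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\lf{\mathfrak l}
\def\nf{\mathfrak n}
\def\tf{\mathfrak t}
\def\If{\mathfrak I}
\def\Mf{\mathfrak M}
\def\Nf{\mathfrak N}
\def\Pf{\mathfrak P}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\SL}{SL}
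\DeclareMathOperator{\GL}{GL}

\title{Sums of norm one elements in CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a CM-field and let $\Sc_K$ be the group of elements of $K$ whose
conjugates all lie on the unit circle. We solve Waring's problem for $\Sc_K$.
If $n$ exceeds the house of $\alpha\in K$ by a constant depending only on $K$, then
$\alpha$ is a sum of $n$ elements of $\Sc_K$ if and only if it is such a sum
everywhere locally.

The main step is a Hasse principle for Kummer varieties attached to products of
modular elliptic curves over an arbitrary totally real field. Harpaz and Skorobogatov
proved this principle assuming the finiteness of Shafarevich--Tate groups.
We prove it without that assumption, using Heegner points and Hilbert modular forms
modulo $2$.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a CM-field, let $k$ be its maximal totally real subfield, and let
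$\alpha\mapsto\bar\alpha$ be the non-trivial automorphism of $K/k$. The group
$$\Sc_K=\{u\in K;\ u\bar u=1\}$$
consists of the elements of $K$ whose conjugates all have modulus one.
Akhtari, Vaaler and Widmer \cite{AVW} treat it as an archimedean analogue of the unit
group. They determine its multiplicative structure and prove that it is effectively
equidistributed. Our subject is its additive structure: which elements of $K$ are sums
of $n$ elements of $\Sc_K$?

There are two evident obstructions. First, $n$ must be at least the house
$\|\alpha\|$, the largest modulus of a conjugate of $\alpha$. Second, there are
congruence conditions. For a place $v$ of $k$ let $K_v=K\otimes_kk_v$ and
$\Sc_v=\{u\in K_v;\ u\bar u=1\}$. For finite $v$ let $I_v$ be the additive group
generated by the elements $u-1$ with $u\in\Sc_v$. A sum of $n$ elements of $\Sc_v$
lies in $n+I_v$, and these conditions are easy to describe.

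\begin{proposition}\label{prop:local}
Let $v$ be a finite place of $k$. If $v$ splits in $K$ then $I_v=K_v$. Otherwise
$I_v$ is an open subgroup of the ring of integers of $K_v$. It is the whole ring if $v$
is inert. It is $\IZ+\Pf$, with $\Pf$ the maximal ideal, if $v$ is ramified and $v\nmid2$.
\end{proposition}

Our main result says that, up to an additive constant in the first condition, there
is no other obstruction.

\begin{theorem}\label{thm:main}
Let $K$ be a CM-field. There is a constant $C_K$ such that for every $\alpha\in K$ and every
integer $n\geq\|\alpha\|+C_K$ the following are equivalent.
\begin{itemize}
\item[(i)] $\alpha$ is a sum of $n$ elements of $\Sc_K$.
\item[(ii)] $\alpha$ is a sum of $n$ elements of $\Sc_v$ for every place $v$ of $k$.
\item[(iii)] $\alpha-n\in I_v$ for every finite place $v$ of $k$.
\end{itemize}
In particular, every $\alpha$ in the ring $\IZ[\Sc_K]$ is a sum of at most
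$\|\alpha\|+C_K+2$ elements of $\Sc_K$.
\end{theorem}

The point is that the number of summands does not depend on the height of $\alpha$.
The constant has to depend on $K$: at a ramified place above an odd prime $p$ every
$u\in\Sc_K$ is $\pm1$ modulo $\Pf$, so some residue classes need $(p-1)/2$ summands.
We have not determined the best value of $C_K$. For $K=\IQ(i)$ the theorem gives the
following.

\begin{corollary}\label{cor:plane}
There is an absolute constant $C$ with the following property. Let $x,y$ be rational numbers
whose denominators are products of primes $p\equiv1\bmod4$. Then $(x,y)$ is a sum of at
most $\sqrt{x^2+y^2}+C$ unit vectors in $\IQ^2$. No other point of $\IQ^2$ is a sum of
unit vectors in $\IQ^2$.
\end{corollary}

Bounds of this shape in $\IQ^m$ are due to Zaks \cite{Za} for $m\geq5$ and to Demasi
\cite{De} for $m\geq4$. For the unit group, Jarden and Narkiewicz \cite{JN} showed
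that no fixed number of summands represents all integers of a number field. Since $\Sc_K$ is
parametrised by a rational function, Theorem \ref{thm:main} is also a case of
Waring's problem for rational functions, which was posed by Im and Larsen \cite{IL}.

Over an algebraic closure the equation in (i) becomes
$$u_1+\cdots+u_n=\alpha,\qquad u_1^{-1}+\cdots+u_n^{-1}=\bar\alpha.$$
For general $\alpha$ this is a Calabi--Yau variety of the kind studied by Hulek and
Verrill \cite{HV}, however large $n$ is. Rational solutions are therefore not expected
to be plentiful enough for a counting argument. We construct them from rational points on Kummer
surfaces, by means of our second theorem.

\begin{theorem}\label{thm:kummer}
Let $k$ be a totally real field, and let $g_1,\ldots,g_J\in k[x]$ be quartic polynomials, each
with Galois group $S_4$. Let $E_i$ be the Jacobian of $y^2=g_i(x)$, and suppose that each
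$E_i$ is modular. Suppose there are finite places $w_1,\ldots,w_J$, not dividing $6$, at
which all the $g_i$ are integral and
$$\ord_{w_j}(\disc g_i)=\delta_{ij}.$$
Assume that for every place $v$ there is $D_v\in k_v^\times$ such that all the genus one
curves $D_vy^2=g_i(x)$ have a $k_v$-point. Then there is $D\in k^\times$ such that each
of the curves $Dy^2=g_i(x)$ has infinitely many $k$-points.
\end{theorem}

For $J=2$ this is the Hasse principle for the Kummer surface $z^2=g_1(x)g_2(x')$.
Modularity is a mild restriction: over a given totally real field all elliptic curves
outside finitely many $j$-invariants are modular \cite[Theorem 5]{FLS}. For this reason
Theorem \ref{thm:main} is unconditional.

Harpaz and Skorobogatov \cite{HS}, building on work of Skorobogatov and Swinnerton-Dyer
\cite{SS}, proved this Hasse principle over any number field, assuming the
finiteness of the relevant Shafarevich--Tate groups. Over $\IQ$ the finiteness that
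their method needs follows from the $2$-converse theorem announced by OpenAI \cite{OA1}; see
Colliot-Th\'el\`ene and Skorobogatov \cite{CS} for Hasse principles obtained in this way.
That theorem is stated over $\IQ$ only, and we do not use it or any other converse theorem.

Several ideas in the proof come from earlier work. Section \ref{sec:twist} is the argument of
\cite{HS}, which in turn follows Mazur and Rubin \cite{MR}. Dividing a form of
weight $3/2$ by the largest possible power of $2$ and multiplying it by a theta function is
a device of Ono and Skinner \cite{OS}, developed for elliptic curves by Ono \cite{On}
and Smith \cite{Sm}. The link between reductions of Heegner points and ternary theta
series comes from Gross \cite{Gr} and from the Jochnowitz congruences of \cite{BD}.
Genus one curves and Kummer surfaces are used to restrict the poles of a
parameter in recent work on Hilbert's tenth problem \cite{OA2,KPV}.

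The paper is arranged as follows. Section \ref{sec:basics} treats the local problem.
Sections \ref{sec:prelim} and \ref{sec:twist} reduce Theorem \ref{thm:kummer} to the case where
each $E_i$ has a $2$-Selmer group of order two. At this stage \cite{HS} invokes the finiteness
assumption. We know only that some further twist of $E_i$ carries a non-trivial Heegner
point, and we have no control over its Selmer group. In Sections \ref{sec:heegner} and
\ref{sec:hecke} we show that such a point exists whenever the primes dividing the twist have
suitable Frobenius classes in a fixed finite extension. The Selmer group of the twist depends on more
than these classes, and in Section \ref{sec:proofkummer} we use this freedom to force
the Heegner point into the required Selmer class. Section \ref{sec:family} turns points on Kummer
surfaces into sums of norm one elements, and Section \ref{sec:proofmain} completes the
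proof of Theorem \ref{thm:main}.

\section{Basics on local norm one groups}\label{sec:basics}
Since $-1\in\Sc_v$, the group $I_v$ is the set of sums of an even number of elements of
$\Sc_v$. It is an ideal of the ring $\IZ[\Sc_v]=\IZ+I_v$.

\begin{lemma}\label{lem:split}
Let $v$ be a finite place that splits in $K$, and let $n\geq4$. Then every element of $K_v$
is a sum of $n$ elements of $\Sc_v$.
\end{lemma}
\begin{proof}
We have $K_v=k_v\times k_v$ and $\Sc_v=\{(x,x^{-1})\}$. If $|ab|_v$ is large then
$X^2-aX+a/b$ has two roots $x,y\in k_v^\times$, and $(a,b)=(x,x^{-1})+(y,y^{-1})$. Every
element of $K_v$ is a sum of two such pairs $(a,b)$. This settles $n=4$, and hence all $n\geq4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By Lemma \ref{lem:split} we may assume that $K_v$ is a field. Then $\Sc_v$ consists of units.
The map $(u,u')\mapsto u+u'$ is a submersion where $u\neq\pm u'$, so $I_v$ is open, and
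hence compact. Let $\pi$ be a uniformiser of $k_v$.

Suppose $v$ is inert, and that the residue field of $k_v$ has $q$ elements. Then $\Sc_v$ contains a
root of unity $\zeta$ of order $q+1$. As $\zeta-1$ is a unit, $I_v$ is the whole compact ring
$\IZ[\Sc_v]$. This ring contains $\zeta$, which generates the residue field of $K_v$, and the
uniformiser $(1+\pi\zeta)/(1+\pi\bar\zeta)-1$. So it is the ring of integers.

Suppose $v\nmid2$ is ramified, say $K_v=k_v(\sqrt\pi)$. For integral $x\in k_v$ the element
$u=\sqrt{1+\pi x^2}+x\sqrt\pi$ lies in $\Sc_v$, and $u-\bar u=2x\sqrt\pi$. These elements
and their products generate $\Pf$. As $2\in I_v$ we get $\IZ+\Pf\subseteq I_v$. Equality
holds because every $u\in\Sc_v$ is $\pm1$ modulo $\Pf$.
\end{proof}

\begin{lemma}\label{lem:localsum}
Let $v$ be finite and let $\Uc$ be an open subgroup of $K_v$. For all sufficiently large $n$,
every element of $n+I_v$ is congruent modulo $\Uc$ to a sum of $n$ elements of $\Sc_v$.
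\end{lemma}
\begin{proof}
For split $v$ use Lemma \ref{lem:split}. Otherwise $I_v$ and $1+I_v$ meet only finitely many
classes modulo $\Uc$. Represent these by sums of even and odd length respectively, and
lengthen the sums by adding pairs $1+(-1)$.
\end{proof}

\begin{lemma}\label{lem:wa}
For every finite set $\Sigma$ of places, $\Sc_K$ is dense in $\prod_{v\in\Sigma}\Sc_v$.
\end{lemma}
\begin{proof}
By Hilbert's Theorem 90 the continuous map $\beta\mapsto\beta/\bar\beta$ sends $K_v^\times$ onto
$\Sc_v$. Now apply weak approximation in $K$.
\end{proof}

\section{Preliminaries on Selmer groups}\label{sec:prelim}
Until the end of Section \ref{sec:proofkummer} we keep the hypotheses of Theorem
\ref{thm:kummer}. Let $G_k$ be the absolute Galois group of $k$, let $E_i^D$ be the quadratic
twist of $E_i$ by $D$, and put $M_i=E_i[2]=E_i^D[2]$. The roots of $g_i$ form a torsor
under $M_i$, with a non-zero class $c_i\in H^1(k,M_i)$. The curve $Dy^2=g_i(x)$ is the
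$2$-covering of $E_i^D$ with class $c_i$. So it has a point over $k$, or over $k_v$, if and only
if $c_i$ is the Kummer class of a point of $E_i^D$ over that field.

The curve $E_i$ has a model given by the cubic resolvent of $g_i$, which has the same discriminant as
$g_i$. Hence $E_i$ has multiplicative reduction of type $\mathrm I_1$ at $w_i$ and good
reduction at $w_j$ for $j\neq i$. An inertia group at $w_i$ acts through a transposition on the roots
of $g_i$ and trivially on those of the other $g_j$. In particular every $c_j$ is unramified at $w_i$.
Since the transpositions generate $S_4$, it also follows that $G_k$ maps onto $S_4^J$.

We call a finite set $\Sigma$ of places \emph{large} if its primes generate the narrow
class group and it contains the following places: the archimedean ones, those dividing $2$ or the
discriminant of $k$, and those at which some $g_i$ is not integral or has non-unit discriminant. Let
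$\Oc_\Sigma$ be the ring of $\Sigma$-integers, a principal ideal domain, and let
$k_\Sigma=\prod_{v\in\Sigma}k_v$. Let $G_\Sigma$ be the Galois group of the maximal
extension unramified outside $\Sigma$, and let $G_\Sigma^2$ be the closed subgroup generated by
the squares. It maps onto $A_4^J$. Class field theory gives
\begin{equation}\label{eq:cft}
G_\Sigma/G_\Sigma^2\cong k_\Sigma^\times/\Oc_\Sigma^\times k_\Sigma^{\times2},
\end{equation}
where the Artin symbol of $\xi\Oc_\Sigma$ corresponds to the class of $\xi$. We set
$$\Dc_\Sigma=\{D\in k^\times;\ D\text{ is a square in }k_v\text{ for all }v\in\Sigma\}.$$
An ideal of $\Oc_\Sigma$ has a generator in $\Dc_\Sigma$ if and only if its Artin symbol in
\eqref{eq:cft} is trivial. This generator is unique up to $\Oc_\Sigma^{\times2}$, because $k$
has no unramified quadratic extension in which all places of $\Sigma$ split.

For the rest of this section we fix $i$ and drop it from the notation. The \emph{type} of
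$x\in G_k$ for $E$ is the order, $1$, $2$ or $3$, of its action on $M$. The type of a
prime $\q\nmid2$ of good reduction is the type of its Frobenius element $\Fr_\q$. Let
$W_v(D)\subseteq H^1(k_v,M)$ be the Kummer image of $E^D(k_v)$. We use the following
facts, for which see \cite[\S2]{MR}, \cite[\S4]{PR} and \cite[\S5]{KMR}.
\begin{itemize}
\item[(a)] Let $v=w$, or let $v\nmid2$ be a prime of good reduction. If $\ord_v(D)$ is even
then $W_v(D)$ is the unramified subgroup.
\item[(b)] If $\q$ has type $3$ then $H^1(k_\q,M)=0$.
\item[(c)] If $\q$ has type $2$ then $H^1(k_\q,M)$ is a plane over $\IF_2$. Its unramified subgroup is
the line $M/(\Fr_\q-1)M$. If $\ord_\q(D)$ is odd then $W_\q(D)$ is a different line.
\item[(d)] Each $H^1(k_v,M)$ carries a quadratic form whose bilinear form is the Tate pairing
and which vanishes on $W_v(D)$ for all $D$. The sum of these forms vanishes on $H^1(k,M)$.
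\end{itemize}
In case (c) the plane has exactly two isotropic lines. So $W_\q(D)$ is the same for all $D$
of odd order at $\q$, and we call it the ramified line. For a class $y$ that is unramified at $\q$ we
write $\loc_\q(y)\in\IF_2$ for its localisation.

For a finite set $Q$ of primes of type $2$, let $\Sel(Q)\subseteq H^1(k,M)$ be the Selmer
group defined by the ramified lines at $Q$ and by $W_v(1)$ elsewhere. Thus
$\Sel(\emptyset)=\Sel_2(E)$. Suppose $\Sigma$ is large, $D\in\Dc_\Sigma$, and $D\Oc_\Sigma$ is a
product of distinct primes of types $2$ and $3$. If $Q$ is the set of those of type $2$, then
\begin{equation}\label{eq:seltwist}
\Sel_2(E^D)=\Sel(Q).
\end{equation}
The next two lemmas are standard.

\begin{lemma}\label{lem:updown}
Let $\q\notin Q$ have type $2$. If $\loc_\q$ is non-zero on $\Sel(Q)$ then $\Sel(Q\cup\{\q\})$
is its kernel. Otherwise $\Sel(Q\cup\{\q\})$ contains $\Sel(Q)$ with index two, and the
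new classes are ramified at $\q$.
\end{lemma}
\begin{proof}
Drop the condition at $\q$. By Poitou--Tate duality the resulting group has a line as its image
in $H^1(k_\q,M)$, and by (d) this line is isotropic. The two cases arise according as it
is the unramified or the ramified line.
\end{proof}

\begin{lemma}\label{lem:cheb}
Let $F/k$ be a finite Galois extension containing $k(M)$, and let $x\in\Gal(F/k)$ have type $2$.
Let $Y\subseteq H^1(k,M)$ be a finite subspace that injects into $H^1(F,M)$. Then every linear
form on $Y$ equals $\loc_\q$ for infinitely many primes $\q$ with Frobenius $x$ in $F$.
\end{lemma}
\begin{proof}
The image of the evaluation map $G_F\to\Hom(Y,M)$ is a $G_k$-submodule. As $M$ is absolutely
irreducible, a proper submodule would vanish on some non-zero $y\in Y$. So the map is
surjective. Hence $x$ has a lift to $G_k$ at which cocycles representing a basis of $Y$ take
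any prescribed values. Now apply Chebotarev's theorem.
\end{proof}

\section{Constructing a suitable twist}\label{sec:twist}

\begin{lemma}\label{lem:twist}
There is $D\in k^\times$, a unit at $w_1,\ldots,w_J$, such that
$\Sel_2(E_i^D)=\{0,c_i\}$ for all $i$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be large. By (a) we may take $D_{w_j}=1$ for all $j$. Choose $x\in G_\Sigma$
corresponding to $(D_v)_{v\in\Sigma}$ under \eqref{eq:cft}. After multiplying $x$ by an element
of $G_\Sigma^2$ we may assume that it fixes a root of each $g_i$. A prime $\q\notin\Sigma$
with Frobenius close to $x$ has a generator $D\in\Oc_\Sigma$ that lies in
$D_vk_v^{\times2}$ for all $v\in\Sigma$. The curves $Dy^2=g_i(x)$ have points at the
places of $\Sigma$. They have points at $\q$, where $g_i$ has a root, and at all other places, where
they have good reduction. Replacing $g_i$ by $Dg_i$, we may assume that
$c_i\in\Sel_2(E_i)$ for all $i$.

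Suppose that $\Sel_2(E_i)$ contains a class $y\neq0,c_i$. Let $\Sigma$ be large for the new
quartics. Choose $x\in G_\Sigma$ corresponding to an element of $k_\Sigma^\times$ that is a
non-square unit at $w_i$ and $1$ elsewhere. Then $x$ moves $\sqrt{\disc g_i}$ and fixes
$\sqrt{\disc g_j}$ for $j\neq i$. So $x$ has type $2$ for $E_i$, and we can adjust it by
$G_\Sigma^2$ to have type $3$ for all other $E_j$.

Let $F$ be the compositum of the fields $k(M_j)$ and the fixed field of $G_\Sigma^2$. The group
$\Gal(F/k)$ has a normal $3$-subgroup with no non-zero invariants in $M_i$, so
$H^1(\Gal(F/k),M_i)=0$. Lemma \ref{lem:cheb} gives a prime $\q\notin\Sigma$ with Frobenius
$x$ in $F$ such that $\loc_\q(c_i)=0$ and $\loc_\q(y)=1$. It has a generator $D$ that is a unit at
$w_i$ and a square at all other places of $\Sigma$. By (a), (b) and Lemma
\ref{lem:updown}, twisting by $D$ leaves $\Sel_2(E_j)$ unchanged for $j\neq i$, and replaces
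$\Sel_2(E_i)$ by a proper subgroup containing $c_i$. The lemma follows by induction.
\end{proof}

Replacing $g_i$ by $Dg_i$ once more, we assume from now on that
\begin{equation}\label{eq:minimal}
\Sel_2(E_i)=\{0,c_i\}\qquad(1\leq i\leq J).
\end{equation}

\section{Heegner points and theta series}\label{sec:heegner}
The aim of this section is the following proposition.

\begin{proposition}\label{prop:coeff}
There is a large set $\Sigma$ such that the following holds for each pair $(E,c)=(E_i,c_i)$.
There are a prime $\lf\in\Sigma$ of type $2$ with $\loc_\lf(c)=1$, and a non-zero function $a$
from the non-zero ideals of $\Oc_\Sigma$ to $\IF_2$, with these properties.
\begin{itemize}
\item[(i)] If $a(\nf)=1$ then $\nf=D\Oc_\Sigma$ with $D\in\Dc_\Sigma$. If moreover $\nf$ is
square-free, then some point of $E^D(k)$ has a Kummer class $z$ with $\loc_\lf(z)=1$.
\item[(ii)] Let $\p\notin\Sigma$. Put $\tau=1$ if $\p$ has type $3$, and $\tau=0$ otherwise. Then
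$$a(\nf\p^2)+\epsilon\, a(\nf)+a(\nf\p^{-2})=\tau\, a(\nf),$$
where $\epsilon=0$ if $\p\mid\nf$, where $\epsilon=1$ if $\p\nmid\nf$, and where $a$ is zero on
non-integral ideals.
\item[(iii)] Let $\tf$ be a fractional ideal of $k$ supported on $\Sigma$. There is a Hilbert
modular form $F_\tf$ of parallel weight $2$, on a principal congruence subgroup of
$\SL_2(\Oc_k)$ of level supported on $\Sigma$, with Fourier coefficients in $\IZ$. Its
$\xi$-th coefficient reduces to $a(\xi\Oc_\Sigma)$ modulo $2$ whenever $\xi$ is totally
positive and $\xi\tf$ is integral and prime to $\Sigma$.
\end{itemize}
\end{proposition}

\subsection*{Results used}
We need five known results. In the first three $E$ is a modular elliptic curve over $k$ with a place of
multiplicative reduction.
\begin{itemize}
\item[(A)] The root number of $E$ is $(-1)^\rho$, where $\rho$ is the corank of its
$2^\infty$-Selmer group \cite{DD}.
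\item[(B)] Let $\Sigma$ be a finite set containing the archimedean places and the places of bad reduction of
$E$. All twists $E^D$ with $D\in\Dc_\Sigma$ have the same root number. If it is $1$
then $L(E^D,1)\neq0$ for some such $D$. If it is $-1$ then $L'(E^D,1)\neq0$ for some
such $D$ \cite[Theorem B]{FH}.
\item[(C)] If $L(E,1)\neq0$ then $E(k)$ is finite \cite[Theorem A]{Zh}.
\end{itemize}

Let $B$ be a quaternion algebra over $k$ that is split at exactly one real place. A hat will denote
finite ad\`eles. The group $\hat B^\times/\hat k^\times$ acts on the right on the tower of
Shimura curves $X_U$ over $k$, indexed by its compact open subgroups $U$. Let $L/k$ be a
totally imaginary quadratic extension that embeds in $B$. The points of the tower with
complex multiplication by $L$ form a single orbit. Each such point $y$ comes with an embedding
$\iota_y:L\to\hat B$, and $\iota_{yg}=g^{-1}\iota_yg$. The stabiliser of $y$ is the image of
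$\iota_y(L^\times)$, and its Galois orbit over $L$ is $y\,\iota_y(\hat L^\times)$.
See \cite[Chapter 3]{YZZ} or \cite[\S3]{CV}.
\begin{itemize}
\item[(D)] Let $E'/k$ be a modular elliptic curve with good reduction outside a finite set $\Sigma_0$,
and suppose $L(E'/L,s)$ has a simple zero at $s=1$. Then there are an algebra $B$ as above, split
at the finite places outside $\Sigma_0$, a point $y$ with complex multiplication by $L$, a level
$U=\prod_vU_v$, and a $k$-morphism $f:X_U\to E'$ with the following properties.
For $v\notin\Sigma_0$ the group $U_v$ is the image of $R_v^\times$, where $R_v$ is a maximal order
containing $\iota_y(\Oc_L)$. For $\p\notin\Sigma_0$ we have $T_\p f=a_\p(E')f$. The sum of $f$ over the
Galois orbit over $L$ of the image of $y$ in $X_U$ has infinite order.
\end{itemize}
This is the Gross--Zagier formula \cite[Theorems 1.2 and 1.3]{YZZ}, with the unramified test vectors of
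\cite{GP}. It gives $f$ up to torsion. As the $k$-morphisms $X_U\to E'$ of finite order form a
finite group, a multiple of $f$ satisfies the Hecke relations exactly.
\begin{itemize}
\item[(E)] Let $\lf\notin\Sigma_0$ be a prime. Let $B'$ be the totally definite algebra that is
ramified at $\lf$ and isomorphic to $B$ at all other finite places. Identify $\hat B'$ with $\hat B$
away from $\lf$. Define $U'$ by replacing $U_\lf$ with the image $U'_\lf$ of the units of the
maximal order of $B'_\lf$. Then $X_U$ has good reduction at $\lf$, and its supersingular points are
parametrised by
$$Z'=B'^\times\backslash\hat B'^\times/\hat k^\times U'.$$
As the level away from $\lf$ varies, this is compatible with the action of the ad\`eles away from
$\lf$. Frobenius acts through a uniformiser of $B'_\lf$. Points with complex multiplication
by $L$ have supersingular reduction if $\lf$ is inert in $L$. See \cite[\S11]{Ca} and \cite[\S3]{CV}.
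\end{itemize}

\subsection*{A family of Heegner points}
We carry out each of the following steps for all $i$ before passing to the next, and we mostly omit the
index $i$.

Twisting $E$ by a non-square unit at $w$ changes the sign of its local root number there. So $E$
has a twist of root number $1$ by a totally negative element of even order at $w$. By (B) there is such
an element $e=e_i$ for which $E'=E^e$ satisfies $L(E',1)\neq0$. By (C) the group $E'(k)$ is finite.
Fix a large set $\Sigma_0$ such that all $e_i$ are $\Sigma_0$-units.

For $D\in\Dc_{\Sigma_0}$ the field $L_D=k(\sqrt{eD})$ is totally imaginary. We identify $E^D(k)$
with the group of points of $E'(L_D)$ that are negated by $\Gal(L_D/k)$. By \eqref{eq:minimal} and
the Cassels--Tate pairing, the $2^\infty$-Selmer group of $E$ has corank one. So by (A) and (B) there
is $D_1\in\Dc_{\Sigma_0}$ such that $L(E'/L_{D_1},s)=L(E',s)L(E^{D_1},s)$ has a simple zero at
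$s=1$. Let $B$, $y_1$, $U$, $R_v$ and $f$ be given by (D). Shrinking $U_v$ at one place of
$\Sigma_0$, we may assume that this $U_v$ is torsion-free. Every $L_D$ embeds in $B$, because it
has the same completions as $L_{D_1}$ at $\Sigma_0$.

For a point $y$ with complex multiplication by $L_D$ put $\beta(y)=\iota_y(\sqrt{eD})$. For
finite $v\in\Sigma_0$ fix a square root of $D_1$ in $k_v$, and let $\Omega_v$ be the
$U_v$-conjugacy class of $\beta(y_1)_v/\sqrt{D_1}$. An \emph{orientation} of $D$ at
$\Sigma_0$ is a choice $s=(s_v)$ of square roots $s_v\in k_v$ of $D$ at the finite places of $\Sigma_0$.
Let $Z(D,s)\subseteq X_U$ be the image of the set of points $y$ with complex multiplication by $L_D$
such that
$$\beta(y)_v\in s_v\Omega_v\quad(v\in\Sigma_0\text{ finite}),\qquad
\iota_y(\Oc_{L_D})\subseteq R_v\quad(v\notin\Sigma_0).$$
At each place these conditions single out one $U_v$-conjugacy class of embeddings. For
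$v\notin\Sigma_0$ this holds because lattices over a local maximal quadratic order are free. By
the Skolem--Noether theorem $Z(D,s)$ is therefore a single Galois orbit over $L_D$. With $\sigma$ the
generator of $\Gal(L_D/k)$, we define
$$P(D,s)=(1-\sigma)\sum_{y\in Z(D,s)}f(y)\in E^D(k).$$
Since $E'(k)$ is finite, one of the points $P(D_1,s)$ has infinite order. Hence there is a largest
integer $m\geq0$ such that
\begin{equation}\label{eq:m}
P(D,s)\in2^mE^D(k)\quad\text{for all }D\in\Dc_{\Sigma_0}\text{ and all }s.
\end{equation}
Choose $D^*=D_i^*$ and $s^*$ with $P(D^*,s^*)\notin2^{m+1}E^{D^*}(k)$. Let $z^*\neq0$ be
the Kummer class of $2^{-m}P(D^*,s^*)$. This point is well defined, as $E^{D^*}(k)[2]=0$.

\begin{lemma}\label{lem:ell}
There are infinitely many primes $\lf\notin\Sigma_0$ of type $2$ with the following properties.
The element $e$ is a non-square at $\lf$, all of $D_1^*,\ldots,D_J^*$ are squares at $\lf$, the
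$2$-part of $E(\IF_\lf)$ is cyclic of order at least $2^{m+1}$, and
$\loc_\lf(c)=\loc_\lf(z^*)=1$.
\end{lemma}
\begin{proof}
Let $F=k(E[2^{m+1}],\sqrt e,\sqrt{D_1^*},\ldots,\sqrt{D_J^*})$, and let $H$ be the normal subgroup
of $\Gal(F/k)$ generated by the inertia groups at $w$. It fixes the square roots, so it embeds
in $\SL_2(\IZ/2^{m+1})$. By Tate's uniformisation each inertia group is the full group of unipotent
matrices fixing some primitive vector. Choose two inertia groups whose fixed lines in $M$ are
different. They generate $\SL_2(\IZ/2^{m+1})$, which is therefore equal to $H$.

Let $Y$ be the span of $c$ and $z^*$. Its elements are unramified at $w$. Suppose $y\in Y$ vanishes
over $F$. Then $y$ defines an affine action of $\Gal(F/k)$ on $M$, and each of our two inertia groups
fixes an affine line pointwise. These lines are not parallel, so $H$ has a fixed point. Thus $y$
vanishes on $H$, and $y=0$ since $M^H=0$.

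A complex conjugation moves $\sqrt e$, fixes each $\sqrt{D_j^*}$, and has determinant $-1$ on
$E[2^{m+1}]$. Multiplying it by an element of $H$ we obtain $x\in\Gal(F/k)$ that has the same
action on the square roots and swaps two basis vectors of $E[2^{m+1}]$. Apply Lemma
\ref{lem:cheb} to $x$ and to a linear form on $Y$ taking the value $1$ at $c$ and at $z^*$.
\end{proof}

Choose distinct primes $\lf_1,\ldots,\lf_J$ by Lemma \ref{lem:ell}, one for each curve, and put
$\Sigma=\Sigma_0\cup\{\lf_1,\ldots,\lf_J\}$. Then $D_i^*\in\Dc_\Sigma$ for all $i$.

\subsection*{Reduction modulo $\lf$}
We now fix $i$, write $\lf=\lf_i$, and use the notation of (E). The square of a uniformiser of
$B'_\lf$ acts trivially on $Z'$, so $f$ maps $Z'$ to $E'(\IF_{\lf^2})$, where $\IF_{\lf^2}$ is the
quadratic extension of $\IF_\lf$. The subgroup of $E'(\IF_{\lf^2})$ negated by $\Fr_\lf$ is
isomorphic to $E(\IF_\lf)$. Let $\kappa$ be a homomorphism from this subgroup onto $\IZ/2^{m+1}$.
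For $D\in\Dc_\Sigma$ the prime $\lf$ is inert in $L_D$, and we also write $\kappa$ for the induced
map on $E^D(k)$. A point of $E^D(k)$ has odd image under $\kappa$ if and only if its Kummer
class $z$ satisfies $\loc_\lf(z)=1$. Define
$$\varphi:Z'\to\IZ/2^{m+1},\qquad\varphi(h)=\kappa\big((1-\Fr_\lf)f(h)\big).$$
Then $T_\p\varphi=a_\p(E')\varphi$ for $\p\notin\Sigma$, and a uniformiser of $B'_\lf$ changes the
sign of $\varphi$.

Let $V\subseteq B'$ be the space of elements of trace zero. The elements of $V_\lf$ with square $e$
form two $U'_\lf$-conjugacy classes $\pm\Omega_\lf$, which a uniformiser interchanges. For
$v=\lf_j$ with $j\neq i$, let $\Omega_v$ be the set of elements of $V_v\cap R_v$ with square $e$.
Let $D\in\Dc_\Sigma$, and let $s$ be an orientation of $D$ at $\Sigma$. We call a pair
$(b,h)\in V\times\hat B'^\times$ \emph{admissible} for $(D,s)$ if $b^2=eD$ and
$$h_v^{-1}bh_v\in s_v\Omega_v\quad(v\in\Sigma\text{ finite}),\qquad
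h_v^{-1}bh_v\in R_v\quad(v\notin\Sigma).$$
With $h$ running over representatives of $Z'$, put
$$\gamma(D,s)=\sum_{h}\varphi(h)\,\#\{b\in V;\ (b,h)\text{ is admissible for }(D,s)\}.$$
This is zero unless $D\in\Oc_\Sigma$, and $\gamma(\lambda^2D,\lambda s)=\gamma(D,s)$ for
$\lambda\in\Oc_\Sigma^\times$.

\begin{lemma}\label{lem:reduction}
If $D$ is a square-free element of $\Oc_\Sigma$ then $\gamma(D,s)=\pm\kappa(P(D,s))$.
\end{lemma}
\begin{proof}
Write $L=L_D$, and let $y$ be a point of the tower above $Z(D,s)$. Let $h\in\hat B'^\times$
represent the reduction of $y$ at all levels away from $\lf$. The element $1+\beta(y)$ fixes $y$.
Its component at $\lf$ lies in $U_\lf$, because $\lf$ is inert in $L$. So its part away from $\lf$ fixes
the reduction of $y$. This means that some element of $B'^\times$ agrees with
$h(1+\beta(y))h^{-1}$ away from $\lf$, up to the centre. Scale this element to have trace $2$, and
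write it as $1+b$. Comparing traces gives $h_v^{-1}bh_v=\beta(y)_v$ for all finite $v\neq\lf$.
At $v=\lf_j$ with $j\neq i$, the element $\sqrt{eD}/s_v$ generates the local ring of integers of $L$,
so the condition $\beta(y)_v\in s_v\Omega_v$ holds. Hence $(b,h)$ is admissible, possibly after
multiplying $h$ by a uniformiser of $B'_\lf$. This only changes the sign of $\varphi$.

Identify $L$ with $k(b)$. All elements of $V$ with square $eD$ are conjugate to $b$. Since $D$ is
square-free, $b$ generates the local ring of integers of $L$ at every $v\notin\Sigma$. So, just as for
$Z(D,s)$, the admissible pairs modulo $B'^\times$ and $\hat k^\times U'$ form the single orbit
$\{(b,\lambda h);\ \lambda\in\hat L^\times\}$. The stabilisers in $\hat L^\times$ for this orbit and
for $Z(D,s)$ coincide, since the embeddings agree away from $\lf$ and $L_\lf^\times$ acts
trivially on both. Thus reduction gives a bijection between the two orbits.

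Finally, $B'^\times/k^\times$ acts freely on $\hat B'^\times/\hat k^\times U'$, because its stabilisers
are finite and some $U_v$ is torsion-free. So $\gamma(D,s)$ is the sum of $\varphi$ over this orbit,
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:recursion}
Let $\p=\pi\Oc_\Sigma$ be a prime, let $D\in\Dc_\Sigma\cap\Oc_\Sigma$, and let
$\chi\in\{0,\pm1\}$ be the quadratic residue symbol of $eD$ modulo $\p$. Then
$$a_\p(E')\gamma(D,s)=\gamma(\pi^2D,\pi s)+\chi\,\gamma(D,s)+N(\p)\,\gamma(\pi^{-2}D,\pi^{-1}s).$$
\end{lemma}
\begin{proof}
Let $b\in V_\p$ with $b^2=eD$. For a lattice $\Lambda\subseteq k_\p^2$ let $[b,\Lambda]$ be $1$ if
$b\Lambda\subseteq\Lambda$ and $0$ otherwise. Since $T_\p$ is self-adjoint, it suffices to show that
$$\sum_{\Lambda'}[b,\Lambda']=[\pi b,\Lambda]+\chi\,[b,\Lambda]+N(\p)\,[\pi^{-1}b,\Lambda],$$
where $\Lambda'$ runs over the $N(\p)+1$ lattices containing $\Lambda$ with index $N(\p)$.
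If $\pi^{-1}b$ preserves $\Lambda$, then $\chi=0$ and $b$ preserves every $\Lambda'$. If $b$
preserves $\Lambda$ but $\pi^{-1}b$ does not, then $b$ has $1+\chi$ stable lines modulo $\p$. If
$\pi b$ preserves $\Lambda$ but $b$ does not, then $\Lambda+b\Lambda$ is the only stable $\Lambda'$.
In the remaining case both sides vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coeff}]
By \eqref{eq:m} and Lemma \ref{lem:reduction}, $\gamma(D,s)$ is divisible by $2^m$ for square-free
$D$. By Lemma \ref{lem:recursion} this holds for all $D$. So $2^{-m}\gamma$ is a function with
values in $\IF_2$. It is non-zero, as $\loc_\lf(z^*)=1$ and $D^*$ can be made square-free by
multiplying it by a square.

The $2$-group of sign changes $s\mapsto\eta s$, with $\eta_v=\pm1$, acts on the $\IF_2$-span of the
translates of this function. Hence the span contains a non-zero invariant
$$a(D,s)=\sum_{\eta\in\mathcal E}2^{-m}\gamma(D,\eta s),$$
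where $\mathcal E$ is some set of sign changes. It depends only on the ideal $D\Oc_\Sigma$. We extend it by
zero to the ideals with no generator in $\Dc_\Sigma$. Property (i) now follows from Lemma
\ref{lem:reduction} and \eqref{eq:m}. Property (ii) follows from Lemma \ref{lem:recursion}, since
$N(\p)$ is odd and $a_\p(E')\equiv\tau\bmod2$.

For (iii), let $\varepsilon$ run over representatives of the totally positive $\Sigma$-units modulo
squares. For totally positive $\xi$ at most one of the $\varepsilon\xi$ lies in $\Dc_\Sigma$, and if none does then
$a(\xi\Oc_\Sigma)=0$. Fix $\varepsilon$. Consider the vectors $(s_v)$, indexed by the finite places of $\Sigma$,
for which every $s_v^2\varepsilon^{-1}\tf$ is trivial at $v$. They form a compact open set on which the sign changes
act freely. Let $\mathcal F$ be a compact open fundamental domain. For $\eta\in\mathcal E$ let
$\Phi_\eta$ be the characteristic function of the compact open set
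$$\eta\mathcal F\prod_{v\in\Sigma\text{ finite}}\Omega_v\ \times\prod_{v\notin\Sigma}(V_v\cap R_v)
\ \subseteq\ \hat V.$$
Lift the values of $\varphi$ to integers $\tilde\varphi(h)$. With
$\mathbf q^\xi=\exp(2\pi i\operatorname{Tr}(\xi z))$, put
$$\Theta_\varepsilon=2^{-m}\sum_{\eta\in\mathcal E}\sum_h\tilde\varphi(h)
\sum_{b\in V}\Phi_\eta(h^{-1}bh)\,\mathbf q^{\,b^2/(e\varepsilon)}.$$
The $\xi$-th coefficient of $\Theta_\varepsilon$ vanishes unless $\varepsilon\xi$ lies in $\Dc_\Sigma$ and
has an orientation in $\mathcal F$. In that case it is an integer that reduces to $a(\xi\Oc_\Sigma)$.
The series $\theta=\sum_{x\in\Oc_k}\mathbf q^{x^2}$ is congruent to $1$ modulo $2$. So
$F_\tf=\theta\sum_\varepsilon\Theta_\varepsilon$ has the required coefficients. It is a linear
combination of theta series of the totally positive quaternary forms $b^2/(e\varepsilon)+x^2$. At every
$v\notin\Sigma$ their test functions are characteristic functions of unimodular lattices. Hence $F_\tf$
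is a modular form of weight $2$ whose level is supported on $\Sigma$.
\end{proof}

\section{Hecke operators modulo $2$}\label{sec:hecke}
In this section we fix $E=E_i$, and we take $\Sigma$ and $a$ from Proposition \ref{prop:coeff}.

\begin{lemma}\label{lem:trace}
There are a finite commutative $\IF_2$-algebra $A$, a continuous class function $t:G_\Sigma\to A$
whose values generate $A$, and a non-zero linear form $\mu:A\to\IF_2$ such that
\begin{equation}\label{eq:frob}
a(\p_1\cdots\p_n)=\mu\big(t(\Fr_{\p_1})\cdots t(\Fr_{\p_n})\big)
\end{equation}
for all $n\geq0$ and all distinct primes $\p_1,\ldots,\p_n$ outside a finite set. Moreover $t(1)=0$ and
\begin{equation}\label{eq:trace}
t(x)t(y)=t(xy)+t(xy^{-1}).
\end{equation}
We have $t(x)^2=1$ if $x$ has type $3$, and $t(x)^2=0$ otherwise.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:coeff}(ii) there is a square-free $\nf_0$ with $a(\nf_0)=1$. Let $\tf$ run
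over representatives of the narrow class group that are supported on $\Sigma$, and let $\Nf$ be a common
level of the forms $F_\tf$, supported on $\Sigma$. By Chevalley's theorem \cite{Ch}, every subgroup of finite
index in $\Oc_k^\times$ contains a congruence subgroup whose modulus avoids any given finite set of primes.
So there is an ideal $\Mf$, divisible by the primes of $\Sigma$, such that
$\Mf$ and all $\tf^{\pm1}\Mf$ are contained in $\Nf$, and every unit $\equiv1\bmod\Mf$ is the square of a unit
$\equiv1\bmod\Nf$. The prime factors of $\Mf$ outside $\Sigma$ may be chosen to avoid any finite
set. We take $\Mf$ prime to $\nf_0$.

Consider ad\`elic Hilbert modular forms on $\GL_2$ of weight $2$ and principal level $\Mf$. Such a form
is a tuple of classical forms, one for each narrow ray class modulo $\Mf$. Represent each class by an
id\`ele $y$ that generates one of the ideals $\tf$. By the choice of $\Mf$, the arithmetic group of this
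component lies in $\Gamma(\Nf)$ up to scalars. So we may place $F_\tf$ on it, scaled so that the ad\`elic
Fourier coefficient at $\xi y$ is the $\xi$-th coefficient of $F_\tf$. For an integral ideal $\nf$ prime to $\Mf$, let
$\tilde a(\nf)$ be the coefficient of the resulting form at an id\`ele that generates $\nf$ and is $1$ at
the primes dividing $\Mf$. Then $\tilde a(\nf)$ is an integer that reduces to $a(\nf)$.

Decomposing the form under the Hecke operators away from $\Mf$ gives
$\tilde a(\nf)=\sum_j\alpha_j\lambda_j(\nf)$, with finitely many systems of eigenvalues $\lambda_j$.
Fix an isomorphism $\IC\cong\overline\IQ_2$. To each $\lambda_j$ is attached a continuous representation
$\rho_j:G_k\to\GL_2(\overline\IQ_2)$, unramified outside $\Mf$, with
$$\sum_{r\geq0}\lambda_j(\p^r)X^r=\det\big(1-\rho_j(\Fr_\p)X\big)^{-1}.$$
For cusp forms see \cite{Ta} and the references there. For Eisenstein series $\rho_j$ is a sum of two
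characters.

Put $t=(\operatorname{tr}\rho_j)_j$, $\delta=(\det\rho_j)_j$ and $T_\nf=(\lambda_j(\nf))_j$. Let
$\IT$ be the $\IZ_2$-algebra generated by the values of $t$ and $\delta$. It is a finitely generated
$\IZ_2$-module. We have $\delta(\Fr_\p)=T_\p^2-T_{\p^2}$. By Chebotarev's theorem a repeated prime in a
product can be replaced by distinct primes with arbitrarily small error. So $\IT$ is spanned
by the $T_\nf$ with $\nf$ prime to $\Mf$ and to any given ideal. Hence the linear form with coefficients
$\alpha_j$ maps $\IT$ to $\IZ_2$. Let $\mu$ be its reduction modulo $2$, and let $A$ be the quotient of
$\IT$ by the largest ideal on which $\mu$ vanishes. Then $\mu(T_\nf)=a(\nf)$, which gives \eqref{eq:frob} and
$\mu\neq0$.

Let $\p\nmid\Mf$. Apply Proposition \ref{prop:coeff}(ii) to $\nf$, $\nf\p$ and $\nf\p^2$, for all $\nf$
prime to $\Mf\p$. This gives $T_{\p^2}=\tau+1$, $T_{\p^3}=\tau T_\p$ and $T_{\p^4}=1$ in $A$. In terms of
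the values of $t$ and $\delta$ at $\Fr_\p$ these read
$$t^2+\delta=\tau+1,\qquad t^3=\tau t,\qquad(t^2+\delta)^2+\delta t^2=1.$$
As $\delta$ is a unit, they imply $t^2=\tau$ and $\delta=1$, both for $\tau=0$ and for $\tau=1$. By
Chebotarev's theorem the same holds on all of $G_k$. Now \eqref{eq:trace} is the usual trace identity for
$2\times2$ matrices.

It remains to see that $t:G_k\to A$ factors through $G_\Sigma$. By \eqref{eq:frob} the functions
$\mu(t(x_1)\cdots t(x_n))$ on $G_k^n$ do not depend on $\Mf$. Given $\p\notin\Sigma$, we can repeat the
construction with $\p\nmid\Mf$. So these functions are unchanged when $x_1$ is multiplied by an element of
inertia at $\p$. By the definition of $A$, so is $t(x_1)$.
\end{proof}

By Proposition \ref{prop:coeff}(i), \eqref{eq:cft} and \eqref{eq:frob},
\begin{equation}\label{eq:support}
\mu\big(t(x_1)\cdots t(x_n)\big)=1\quad\text{implies}\quad x_1\cdots x_n\in G_\Sigma^2.
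\end{equation}
We also record two consequences of \eqref{eq:trace}. For all $x\in G_\Sigma$ we have
\begin{alignat}2
t(xy^3)&=t(x)t(y)&\qquad&\text{if $y$ has type }3,\label{eq:cube}\\
t(xy^4)&=t(x)&&\text{if $y$ has type }1.\label{eq:fourth}
\end{alignat}
Indeed, $t(xy^3)=t(xy^2)t(y)+t(xy)=t(xy)(t(y)^2+1)+t(x)t(y)$. Similarly
$t(xy^4)+t(x)=t(xy^2)t(y^2)$, and $t(y^2)=t(y)^2$.

\begin{lemma}\label{lem:list}
There are $x_1,\ldots,x_n\in G_\Sigma$, each of type $2$ or $3$, such that
$$\mu\big(t(x_1)\cdots t(x_n)\,t(y_1)\cdots t(y_l)\big)=1$$
for every $l\geq0$ and all $y_1,\ldots,y_l$ of type $3$ with $y_1\cdots y_l\in G_\Sigma^2$.
\end{lemma}
\begin{proof}
Let $\If\subseteq A$ be the ideal generated by the $t(x)$ with $x$ of type $2$. It is nilpotent. The
elements $y$ with $t(xy)\equiv t(x)\bmod\If$ for all $x$ form an open normal subgroup $H$ of $G_\Sigma$.
By \eqref{eq:trace} it contains the square of every element of type $2$.

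Let $G^+$ be the subgroup of index two consisting of the elements of types $1$ and $3$. If $x$ has type $2$
and $y\in G^+$, then $x^2$ and $(xy)^2$ lie in $H$. So conjugation by $x$ inverts the image of
$G^+$ in $G_\Sigma/H$, and this image is abelian. It is generated by elements of type $3$, so by
\eqref{eq:cube} its exponent divides $6$. Therefore $y\mapsto y^3$ is a homomorphism $G^+\to G_\Sigma/H$
that is trivial on $G_\Sigma^2$. For $y_1,\ldots,y_l$ as in the lemma we get $y_1^3\cdots y_l^3\in H$.
Applying \eqref{eq:cube} with $x$ of type $3$, for which $t(x)$ is a unit, we find
\begin{equation}\label{eq:one}
t(y_1)\cdots t(y_l)\equiv1\bmod\If.
\end{equation}

Next let $y$ have type $1$. Then $y^4$ and $y^6$ lie in $H$, and so does $y^2$. By \eqref{eq:trace} we get
$t(x)t(y)\in\If$ for all $x$, and so $t(y)\in\If$. Hence $A/\If$ is spanned by products of values of $t$
at elements of type $3$.

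Let $r\geq0$ be maximal with $\mu(\If^r)\neq0$. The space $\If^r/\If^{r+1}$ is spanned by products
$t(x_1)\cdots t(x_n)$ in which $r$ of the $x_j$ have type $2$ and the others have type $3$. Choose such a
product on which $\mu$ is $1$. The lemma follows from \eqref{eq:one}.
\end{proof}

\begin{lemma}\label{lem:separate}
In Lemma \ref{lem:list} we can choose $x_1,\ldots,x_n$ to have type $3$ for every $E_j$ with $j\neq i$.
\end{lemma}
\begin{proof}
We modify the list without changing its types for $E_i$ or the product $t(x_1)\cdots t(x_n)$. Recall that
$G_\Sigma$ maps onto $\prod_j\GL(M_j)$. Let $j\neq i$. By \eqref{eq:support} an even number of the
elements have type $2$ for $E_j$. Choose $y$ of type $3$ for $E_i$, of type $2$ for $E_j$, and of type $1$
for the other curves. Multiply each of those elements by $y^3$. By \eqref{eq:cube} the product is multiplied
by an even power of $t(y)$, which is $1$.

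After doing this for all $j\neq i$, every element has type $1$ or $3$ for these $E_j$. We make all
these types $3$ by multiplying by elements $y^4$ with $y$ of type $1$ for $E_i$. By \eqref{eq:fourth} the
product does not change.
\end{proof}

\section{Proof of Theorem \ref{thm:kummer}}\label{sec:proofkummer}
For each $i$ take the list from Lemma \ref{lem:separate}, and join these $J$ lists into one list
$x_1,\ldots,x_n$. The product of each of the $J$ lists lies in $G_\Sigma^2$, by \eqref{eq:support}. So Lemma
\ref{lem:list} gives
$$\mu_i\big(t_i(x_1)\cdots t_i(x_n)\big)=1\qquad(1\leq i\leq J).$$
Each $x_j$ has type $3$ for all the curves, except that it may have type $2$ for one of them.

Let $F/k$ be a finite Galois extension, unramified outside $\Sigma$, that splits all the $g_i$ and through
which all the $t_i$ factor. Choose \emph{any} distinct primes $\p_1,\ldots,\p_n$ with Frobenius elements
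$x_1,\ldots,x_n$ in $F$, outside $\Sigma$ and outside the finite sets in Lemma \ref{lem:trace}. Then
$a_i(\p_1\cdots\p_n)=1$ for all $i$. So $\p_1\cdots\p_n$ has a generator $D\in\Dc_\Sigma$. Let $Q_i$ be
the set of those $\p_j$ that have type $2$ for $E_i$. By Proposition \ref{prop:coeff}(i) and
\eqref{eq:seltwist}, for each $i$ some point of $E_i^D(k)$ has a Kummer class $z_i$ with
\begin{equation}\label{eq:key}
z_i\in\Sel_i(Q_i),\qquad\loc_{\lf_i}(z_i)=1.
\end{equation}
We will choose the primes so that $\Sel_i(Q_i)=\{0,c_i\}$. The sets $Q_i$ are disjoint, so we can treat
one curve at a time. We drop the index and write $Q=\{\q_1,\ldots,\q_r\}$. The number $r$ is even by
\eqref{eq:support}.

\begin{lemma}\label{lem:survive}
For every choice of the primes we have $\loc_\q(c)=0$ for all $\q\in Q$.
\end{lemma}
\begin{proof}
The value $\loc_\q(c)$ depends only on the Frobenius class of $\q$ in $F$. So it suffices to consider one
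choice, and we make it as follows. By \eqref{eq:minimal} and Lemma \ref{lem:updown} we have
$\Sel(\{\lf\})=0$. Suppose $\q_1,\ldots,\q_{j-1}$ have been chosen, and let
$Y=\Sel(\{\lf,\q_1,\ldots,\q_{j-1}\})$. A class in $Y$ that vanishes over $F$ is unramified at
$\q_1,\ldots,\q_{j-1}$. It is then trivial at these primes, so it lies in $\Sel(\{\lf\})=0$. Thus Lemma
\ref{lem:cheb} allows us to choose $\q_j$ with $\loc_{\q_j}(Y)=0$. By Lemma \ref{lem:updown} the dimension grows
by one at each step, and so
$$\dim\Sel(Q\cup\{\lf\})=r.$$
By \eqref{eq:key} the map $\loc_\lf$ is non-zero on $\Sel(Q)$. Hence Lemma \ref{lem:updown} gives
$\dim\Sel(Q)=r+1$. The map from $\Sel(Q)$ to the sum of the $r$ ramified lines therefore has a non-zero
kernel. This kernel lies in $\Sel(\emptyset)=\{0,c\}$. So $c$ is trivial at every $\q\in Q$.
\end{proof}

We now choose the primes afresh, two at a time. Suppose that $j<r$ is even and
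$\Sel(\{\q_1,\ldots,\q_j\})=\{0,c\}$, as is the case for $j=0$. Take any $\q_{j+1}$ with the prescribed
Frobenius class. By Lemmas \ref{lem:survive} and \ref{lem:updown}, the group $\Sel(\{\q_1,\ldots,\q_{j+1}\})$ is
spanned by $c$ and a class $y$ that is ramified at $\q_{j+1}$. In particular $y$ does not vanish over $F$. By Lemma
\ref{lem:cheb} we can choose $\q_{j+2}$ with $\loc_{\q_{j+2}}(y)=1$. Since $\loc_{\q_{j+2}}(c)=0$, we get
$\Sel(\{\q_1,\ldots,\q_{j+2}\})=\{0,c\}$.

In this way we reach $\Sel_i(Q_i)=\{0,c_i\}$ for all $i$. Then \eqref{eq:key} forces $z_i=c_i$, so the
curve $Dy^2=g_i(x)$ has a $k$-point and is isomorphic to $E_i^D$. A point with Kummer class $c_i$ has infinite
order, because $E_i^D(k)[2]=0$. This proves Theorem \ref{thm:kummer}.

\section{A family of Kummer surfaces}\label{sec:family}
We return to the CM-field $K$. Write $K=k(\sqrt d)$ with $d\in\Oc_k$ and $d^2\neq1$, and put
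$$\nu(x)=x^2-d,\qquad g_T(x)=T\nu(x)^2+x.$$
A direct calculation gives
\begin{equation}\label{eq:disc}
\disc g_T=-T^2(256d^3T^2+27).
\end{equation}
We consider the surfaces
\begin{equation}\label{eq:surface}
z^2=g_{dT}(x)\,g_T(x'),\qquad z\neq0.
\end{equation}

\begin{lemma}\label{lem:family}
There are a finite set $\Sigma$ of places, containing the archimedean ones, and non-empty open sets
$\mathcal V_v\subseteq k_v$ for $v\in\Sigma$, with the following property. Let $\Tc$ be the set of $T\in k$
that lie in $\mathcal V_v$ for all $v\in\Sigma$ and are integral at all places outside $\Sigma$ that do not
split in $K$. Then \eqref{eq:surface} has a solution in $k$ for all but finitely many $T\in\Tc$.
\end{lemma}
\begin{proof}
We arrange that Theorem \ref{thm:kummer} applies to the quartics $g_{dT}$ and $g_T$.

First we consider local solubility. If $v$ splits in $K$ then $x=x'=z=\sqrt d$ is a solution for every $T$.
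Suppose $v\nmid2d$ is finite and $T$ is integral at $v$. The reductions of both quartics have a linear term
and no cubic term, so neither is a constant times a square. By Weil's bound each takes a non-zero square
value, provided the size of the residue field exceeds an absolute constant. So there is a solution in $k_v$.
At the finitely many remaining places, including the archimedean ones, we require $T$ to be close to
$0$. Then there is a solution with $x=x'=1$. All further conditions will be imposed at new places and will
keep $T$ integral there.

The polynomial $g_T$ is irreducible over $k(T)$. Its Galois group contains a transposition, since
\eqref{eq:disc} has a simple zero, and a $3$-cycle, by the Newton polygon at $T=0$. So the group is $S_4$.
By Hilbert's irreducibility theorem there is $T_0\in k$ such that both $g_{T_0}$ and $g_{dT_0}$ have Galois
group $S_4$. For each of these two quartics choose a large prime modulo which it is irreducible, and one modulo
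which it has an irreducible cubic factor. We require $T\equiv T_0$ modulo these four primes. Then $g_T$ and
$g_{dT}$ have Galois group $S_4$.

Next choose two more primes $w_1,w_2\nmid6d(d^2-1)$ at which $-3d$ is a square. We require
$$\ord_{w_1}(256d^5T^2+27)=1,\qquad\ord_{w_2}(256d^3T^2+27)=1.$$
These are non-empty open conditions. As $d^2-1$ is a unit at both primes, \eqref{eq:disc} shows that the
hypothesis on the discriminants holds.

Finally, the $j$-invariants of the two Jacobians are non-constant functions of $T$, because they have poles at the
simple zeros of the discriminants. By \cite[Theorem 5]{FLS} both curves are modular for all but finitely many
$T\in k$. For the remaining $T\in\Tc$, Theorem \ref{thm:kummer} gives $x,x'\in k$ such that $g_{dT}(x)$ and
$g_T(x')$ are non-zero and lie in the same square class.
\end{proof}

Call a subset $\mathcal X\subseteq K$ \emph{short} if there are positive integers $m$ and $C$ such that
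$mx$ is a sum of at most $C$ elements of $\Sc_K$ for every $x\in\mathcal X$. Since $\Sc_K$ is a group containing
$-1$, the union, sum, difference and product of two short sets are short.

\begin{lemma}\label{lem:short}
Finite subsets of $K$ are short. For $j=0,1,2$ the set $\{x^j/\nu(x);\ x\in k\}$ is short.
\end{lemma}
\begin{proof}
For $x\in k$ the element $u=(x+\sqrt d)/(x-\sqrt d)$ lies in $\Sc_K$, and
$$u+\bar u-2=\frac{4d}{\nu(x)},\qquad u-\bar u=\frac{4x\sqrt d}{\nu(x)}.$$
The $\IQ$-span of $\Sc_K$ is a subfield of $K$. It contains the quotient $x/\sqrt d$ of these two elements
for every $x\in k$, so it is $K$. Hence finite sets are short. The two formulas now give the cases $j=0,1$,
and $x^2/\nu(x)=1+d/\nu(x)$ gives $j=2$.
\end{proof}

\begin{lemma}\label{lem:Tshort}
The set $\Tc$ of Lemma \ref{lem:family} is short.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:short} we may discard finitely many elements. So let $T\in\Tc$ be non-zero, and let
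$(x,x',z)$ be a solution of \eqref{eq:surface} in $k$. Put $r=x/(d\nu(x)^2)$ and $r'=x'/\nu(x')^2$. Then
$$g_{dT}(x)=d\nu(x)^2(T+r),\qquad g_T(x')=\nu(x')^2(T+r').$$
Hence $d(T+r)(T+r')=y^2T^2$ for some $y\in k$. Subtracting $dT^2$ gives
$$T^2=aT+b,\qquad\text{where}\quad a=\frac{d(r+r')}{\nu(y)},\quad b=\frac{drr'}{\nu(y)}.$$
By Lemma \ref{lem:short} the elements $a$ and $b$ lie in a short set that does not depend on $T$. We have
$T\nu(T)=aT^2+(b-d)T$, and so
$$T=a\,\frac{T^2}{\nu(T)}+(b-d)\,\frac T{\nu(T)}.$$
Another application of Lemma \ref{lem:short} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:ball}
There are a finite set $\Sigma$ of places containing the archimedean ones, neighbourhoods $\Uc_v$ of $0$ in
$K_v$ for $v\in\Sigma$, and an even integer $C$ with the following property. Suppose $\beta\in K$ lies in $\Uc_v$
for all $v\in\Sigma$ and is integral at all non-split places outside $\Sigma$. Then $\beta$ is a sum of
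exactly $C$ elements of $\Sc_K$.
\end{lemma}
\begin{proof}
Infinitely many places split in $K$, so by strong approximation $\Tc$ contains an element $T_1$. By Lemmas
\ref{lem:short} and \ref{lem:Tshort} the set $\mathcal X=(\Tc-T_1)+\sqrt d\,(\Tc-T_1)$ is short. So there are
$m$ and an even $C$ such that every element of $m\mathcal X$ is a sum of at most $C/2$ elements of $\Sc_K$.
Doubling these sums and adding pairs $1+(-1)$, we write every element of $2m\mathcal X$ as a sum of exactly $C$
elements. Add the places dividing $2md$ to the set $\Sigma$ of Lemma \ref{lem:family}. If the $\Uc_v$ are small
enough, then every $\beta$ as in the statement lies in $2m\mathcal X$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
It is clear that (i) implies (ii) and that (ii) implies (iii). Take $\Sigma$, $\Uc_v$ and $C$ from Lemma
\ref{lem:ball}. We may assume that $\Uc_v$ is a group for finite $v$. Choose $n_0\geq2$ such that Lemma
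\ref{lem:localsum} applies to $\Uc_v$ for all finite $v\in\Sigma$ and all lengths at least $n_0$. We put
$C_K=C+n_0$.

Suppose that $n\geq\|\alpha\|+C_K$ and that (iii) holds. Let $n'=n-C$. Since $2\in I_v$, we have
$\alpha\in n'+I_v$ for every finite $v$. So for finite $v\in\Sigma$ the element $\alpha$ is congruent
modulo $\Uc_v$ to a sum of $n'$ elements of $\Sc_v$. For archimedean $v$ it is equal to such a sum, because
$n'\geq\max\{2,\|\alpha\|\}$. By Lemma \ref{lem:wa} there are $u_1,\ldots,u_{n'}\in\Sc_K$ such that
$$\beta=\alpha-u_1-\cdots-u_{n'}\in\Uc_v\quad\text{for all }v\in\Sigma.$$
At the non-split places outside $\Sigma$ the $u_j$ are units, and $\alpha$ is integral by Proposition
\ref{prop:local}. By Lemma \ref{lem:ball} the element $\beta$ is a sum of $C$ elements of $\Sc_K$. This
proves (i).

If $\alpha\in\IZ[\Sc_K]$ then $\alpha$ is a sum of $n_1$ elements of $\Sc_K$ for some $n_1$. So (iii) holds
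for every $n\equiv n_1\bmod2$, and the last assertion of the theorem follows.

For Corollary \ref{cor:plane} let $K=\IQ(i)$ and $\alpha=x+iy$. The condition on the denominators says that
$\alpha$ is integral at $2$ and at the inert primes, which is necessary by Proposition \ref{prop:local}.
Conversely, $I_2=(1+i)\IZ_2[i]$. So for such $\alpha$ condition (iii) holds for all $n$ of one parity, and the
theorem applies.

\end{document}
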